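\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb{R}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\Box$\medskip}
\allowdisplaybreaks

\begin{document}
\title{\bf Transition fronts in unbounded domains with convex branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent This paper classifies the fronts of a bistable reaction-diffusion equation, with Neumann boundary conditions, in domains made of a bounded junction and finitely many convex branches. The branches need not have bounded width or any symmetry. We prove that the fronts coming from infinity are in one-to-one correspondence with the nonzero finite measures on the set of directions of the half-lines contained in the branches. If no blocking occurs, every transition front is one of them. In a convex domain, each front is located by the logarithm of a positive solution of a linear elliptic problem, up to an error depending only on the dimension and the reaction, and we determine all these positive solutions. As a consequence, a convex branch whose half-lines all have the same direction carries exactly one front up to time shifts, however fast it widens, whereas a branch containing a sector carries an infinite-dimensional family.
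\end{abstract}

\section{Introduction}

We study the entire solutions, that is, the solutions defined for all times, of the equation
\be\label{eq}
\left\{\begin{array}{ll}
u_t-\Delta u=f(u), & t\in\R,\ x\in\Omega,\\
\partial_\nu u=0, & t\in\R,\ x\in\partial\Omega.
\end{array}\right.
\ee
Here $\Omega$ is an unbounded smooth domain of $\R^N$, $N\ge2$, and $\nu$ is its outward unit normal. By a smooth domain we mean a connected open set whose boundary is uniformly of class $C^{2,\alpha}$ for some $\alpha\in(0,1)$. All solutions of \eqref{eq} are classical and take values in $[0,1]$. The reaction $f\in C^{1,1}([0,1])$ is bistable with positive mass: for some $\theta\in(0,1)$,
\[
f(0)=f(1)=0,\quad f'(0),f'(1)<0,\quad f<0\hbox{ in }(0,\theta),\quad f>0\hbox{ in }(\theta,1),\quad \int_0^1f>0.
\]
By \cite{FM}, there is a unique pair $(c,\phi)$ such that
\be\label{phi}
\phi''+c\phi'+f(\phi)=0,\qquad \phi(-\infty)=1,\quad \phi(0)=1/2,\quad \phi(+\infty)=0,
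\ee
and it satisfies $c>0$ and $\phi'<0$. Throughout the paper,
\[
k:=c/2 .
\]

We now describe the domains. For an unbounded convex domain $H$, let
\[
\Sigma(H)=\{e\in\mathbb S^{N-1}:\ H+se\subset H\hbox{ for all }s\ge0\}.
\]
This nonempty compact set consists of the directions of the half-lines contained in $H$. Let $B_L$ be the closed ball of radius $L$ centered at the origin.

\begin{definition}
A smooth domain $\Omega$ has convex branches if there are $L>0$, $m\ge1$ and unbounded smooth convex domains $H_1,\dots,H_m$ such that the sets $\overline{H_i}\setminus B_L$ are pairwise disjoint and
\[
\Omega\setminus B_L=\bigcup_{i=1}^m H_i\setminus B_L .
\]
We denote by $\Sigma$ the disjoint union of $\Sigma(H_1),\dots,\Sigma(H_m)$.
\end{definition}

The junction $\Omega\cap B_L$ is arbitrary. The branches can be half-cylinders, paraboloids, rounded cones, slabs, or convex sets with no symmetry at all.

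Let us review what is known, starting with branches of bounded width. A planar front sent from a straight branch generates an entire solution, which may cross the junction or be blocked \cite{BBC}; asymptotically straight branches are treated in \cite{P}. Guo, Hamel and Sheng \cite{GHS} constructed the solutions that start from planar fronts in any subset of the straight branches, with arbitrary time shifts. They conjectured that there is no other transition front when propagation is complete. Guo \cite{G} proved this, in a form that allows curved branches and variable coefficients, provided that the width is bounded and that existence and uniqueness of fronts in each branch are assumed. For combustion reactions in cylindrical branches, see \cite{YSW}.

Much less is known when the width is unbounded. Hamel and Zhang \cite{HZ} studied the solution that passes from a half-cylinder into a cone, and Berestycki, Hamel and Matano \cite{BHM} the one that comes from a planar front and meets an obstacle. In the whole space there are many non-planar fronts \cite{H}, and those with finitely many facets were classified by Guo and Wang \cite{GW}. A description of the bistable traveling fronts of $\R^N$ by measures is proposed in \cite[Problem~3]{KW}. It is modeled on a conjecture of Hamel and Nadirashvili \cite{HN} for the Fisher--KPP equation, which was recently proved in \cite{GWZ}. The constructions in $\R^N$ superpose planar fronts. In a widening branch, planar fronts do not satisfy the boundary condition. To our knowledge, the fronts that can come out of such a branch had not been determined, even for a paraboloid.

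Our purpose is to determine them for every convex branch. We first recall the notion of transition front. Let $d_\Omega$ be the geodesic distance in $\overline\Omega$.

\begin{definition}[\cite{BH}]\label{TF}
An entire solution $0<u<1$ of \eqref{eq} is a transition front connecting $0$ and $1$ if, for every $t$, the domain $\Omega$ is the disjoint union of two nonempty open sets $\Omega_t^\pm$ and of their common boundary $\Gamma_t$ in $\Omega$, and the following holds uniformly in $t$.

{\rm(i)} For every $M>0$ there is $r_M$ such that each point of $\Gamma_t$ is within geodesic distance $r_M$ of two points $y^\pm\in\Omega_t^\pm$ with $d_\Omega(y^\pm,\Gamma_t)\ge M$.

{\rm(ii)} For every $\varepsilon>0$ there is $M_\varepsilon$ such that, if $d_\Omega(x,\Gamma_t)\ge M_\varepsilon$, then $u(t,x)\ge1-\varepsilon$ for $x\in\Omega_t^+$ and $u(t,x)\le\varepsilon$ for $x\in\Omega_t^-$.
\end{definition}

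It is also required in \cite{BH} that $\Gamma_t$ lie in a bounded number of graphs; we shall not use this. The solutions that come from infinity are singled out by the next definition, which is close to the notion of bounded width of \cite{Z}. It concerns only the remote past, and it says nothing about the shape of the level sets.

\begin{definition}
An entire solution $0<u<1$ is an incoming front if $u(t,\cdot)\to0$ locally uniformly in $\overline\Omega$ as $t\to-\infty$, and if for every $\varepsilon\in(0,1/2)$ there are $\tau_\varepsilon>0$ and $t_\varepsilon\in(-\infty,+\infty]$ such that
\be\label{P}
\big(u(t,x)\ge\varepsilon\ \hbox{ and }\ t+\tau_\varepsilon\le t'\le t_\varepsilon\big)\ \Longrightarrow\ u(t',x)\ge1-\varepsilon .
\ee
\end{definition}

In a convex domain $H$, the incoming fronts are governed by the linear problem
\be\label{lin}
\Delta w=k^2w\ \hbox{ in }H,\qquad \partial_\nu w=0\ \hbox{ on }\partial H .
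\ee
Our first result gives all its positive solutions. Let $P_s$ be the Neumann heat semigroup of $H$. For a compact set $X$, let $\mathcal M(X)$ be the set of nonzero finite nonnegative Borel measures on $X$.

\begin{theorem}\label{th-lin}
Let $H$ be an unbounded smooth convex domain and let $o\in H$. For every $e\in\Sigma(H)$, the limit
\[
w_e(x)=\lim_{S\to+\infty}\frac{P_S[y\mapsto\E^{k e\cdot y}](x)}{P_S[y\mapsto\E^{k e\cdot y}](o)}
\]
exists locally uniformly in $\overline H$, and it is continuous in $e$. The map $\mu\mapsto w_\mu:=\int w_e\,d\mu(e)$ is a bijection from $\mathcal M(\Sigma(H))$ onto the set of positive solutions of \eqref{lin}.
\end{theorem}

\begin{theorem}\label{th-convex}
Let $\Omega=H$ be as in Theorem~\ref{th-lin} and let $\mu\in\mathcal M(\Sigma(H))$. As $\tau\to-\infty$, the solution equal to $\phi(-k^{-1}\log w_\mu-c\tau)$ at time $\tau$ converges locally uniformly to an entire solution $U_\mu$. The map $\mu\mapsto U_\mu$ is a bijection from $\mathcal M(\Sigma(H))$ onto the set of incoming fronts. Moreover:

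{\rm(i)} $\partial_tU_\mu>0$, and \eqref{P} holds with $t_\varepsilon=+\infty$;

{\rm(ii)} $U_\mu\le U_{\mu'}$ if and only if $\mu\le\mu'$, and $U_\mu(t+h,x)=U_{\E^{c^2h/2}\mu}(t,x)$;

{\rm(iii)} the time $T_\mu(x)$ at which $U_\mu(\cdot,x)=1/2$ satisfies
\be\label{position}
\Big|T_\mu(x)+\frac2{c^2}\log w_\mu(x)\Big|\le C\quad\hbox{for all }x\in\overline H,
\ee
where $C$ depends only on $N$ and $f$.
\end{theorem}

We turn to a domain with convex branches, and fix a point $o_i$ in each $H_i$. A measure $\mu\in\mathcal M(\Sigma)$ is a family of measures $\mu_i$ on $\Sigma(H_i)$, not all zero. Let $U^i_{\mu_i}$ be the front of $H_i$ given by Theorem~\ref{th-convex}, with $U^i_0=0$.

\begin{theorem}\label{th-branch}
Let $\Omega$ have convex branches. For every $\mu\in\mathcal M(\Sigma)$, there is a unique entire solution $u_\mu$ of \eqref{eq} such that, as $t\to-\infty$,
\be\label{emanate}
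\left\{\begin{array}{rl}
u_\mu(t,x)-U^i_{\mu_i}(t,x)\to0 & \hbox{uniformly in }\overline{H_i}\setminus B_L,\hbox{ for }i=1,\dots,m,\\[2pt]
u_\mu(t,x)\to0 & \hbox{uniformly in }\overline\Omega\cap B_L .
\end{array}\right.
\ee
It is increasing in time, and $\mu\mapsto u_\mu$ is a bijection from $\mathcal M(\Sigma)$ onto the set of incoming fronts.
\end{theorem}

Theorem~\ref{th-branch} holds whether or not the junction blocks the fronts. To reach all transition fronts we exclude blocking, as in \cite{G,GHS}, here by the condition
\be\label{CP}
\hbox{every stationary solution $p$ of \eqref{eq} with $\sup_\Omega p=1$ is identically $1$.}
\ee
Some such condition is needed, because a blocking junction can carry stationary transition fronts \cite{BBC}.

\begin{theorem}\label{th-TF}
Let $\Omega$ have convex branches and satisfy \eqref{CP}. Then every transition front connecting $0$ and $1$ is equal to $u_\mu$ for exactly one $\mu\in\mathcal M(\Sigma)$. Condition \eqref{CP} always holds if $\Omega$ is convex.
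\end{theorem}

These theorems show how far the finite-dimensional picture of \cite{G,GHS} extends. What matters is not the width of a branch but its set of directions.

\begin{corollary}\label{cor}
Assume that $\Sigma(H_i)=\{e_i\}$ for every $i$. Then each $H_i$ has exactly one incoming front $U^i$, up to time shifts. The incoming fronts of $\Omega$ are the solutions emanating from $U^i(t+\sigma_i,x)$ in the branches $i\in I$ and from $0$ in the others, where $\emptyset\neq I\subset\{1,\dots,m\}$ and $(\sigma_i)\in\R^I$ are arbitrary. If instead some branch contains an infinite planar sector, the incoming fronts form an infinite-dimensional family.
\end{corollary}

\begin{remark}
Unlike \cite{G}, we treat only the homogeneous equation and convex branches. We also do not decide which $u_\mu$ are transition fronts in the sense of Definition~\ref{TF}. Not all of them are: two fronts entering a cylinder from its two ends annihilate each other.
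\end{remark}

Let us explain the method. The function $Y=\exp(-k(\phi^{-1}(u)+ct))$ turns out to be a subsolution of $Y_t=\Delta Y-k^2Y$ ahead of the front and a supersolution behind it. We integrate $Y$ against two backward heat kernels, tuned so that one sees only the region ahead of the front and the other only the region behind. This gives two almost monotone quantities, with opposite monotonicities, and the Li--Yau inequality allows us to compare them. No expansion in the curvature is needed, so ridges of the front and reflections on the boundary require no separate treatment.

Several ingredients come from earlier work. The exponent $c/2$ and the Hopf--Cole transform appear in the study of forced mean curvature motion by Monneau, Roquejoffre and Roussier-Michon \cite{MRR}. Initial data made from the logarithm of a linear solution are used for the Fisher--KPP equation in \cite{GWZ}. The phase $\phi^{-1}(u)$ and the bound on its gradient are classical in the theory of sharp interfaces \cite{BSS,I}, and \cite{I} combines such a bound with a backward heat kernel. We also use the two-point maximum principle as in \cite{AC}, sliding in time as in \cite{BH,GH,KW}, and the sub- and supersolutions of \cite{FM}. Theorem~\ref{th-lin} identifies a minimal Martin boundary. It is classical for $H=\R^N$, and related boundaries have been computed for reflected Brownian motions in half-planes and wedges \cite{EF,Pe}.

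Section~2 constructs the fronts in a convex domain. Section~3 contains the proof of Theorem~\ref{th-lin}. Section~4 shows that there are no other fronts and completes the proofs of Theorems~\ref{th-convex}--\ref{th-TF}. Examples are given in Section~5.

\section{Existence of entire solutions}

In this section, $H$ is an unbounded smooth convex domain and \eqref{eq} is set in $H$. The letter $C$ denotes constants that depend only on $N$ and $f$. We shall often use that $(x-y)\cdot\nu(x)\ge0$ for $x\in\partial H$ and $y\in\overline H$, with strict inequality if $y\in H$.

\subsection{The heat semigroup}

A function on $\overline H$ is called \emph{admissible} if it is of the form $\E^{-k\psi}$ with $\psi$ $1$-Lipschitz. Let $p_s(x,y)$ be the kernel of $P_s$, and set
\[
Q_s=\E^{-k^2s}P_s .
\]
The kernel and its derivatives have Gaussian decay, which justifies the integrations by parts below. Solutions of the heat equation with exponential growth are determined by their initial values. By convexity, for every admissible $Y$,
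\be\label{LY}
|\nabla_y\log p_s|^2\le\partial_s\log p_s+\frac N{2s},\qquad |\nabla P_sY|\le P_s|\nabla Y| .
\ee
The first inequality also holds for $P_sY$ in place of $p_s$, and it gives
\be\label{Har}
P_1Y(y)\le s^{N/2}\exp\Big(\frac{|x-y|^2}{4(s-1)}\Big)P_sY(x)\quad\hbox{for }s>1,\ x,y\in\overline H .
\ee
These are the Li--Yau and Bakry--\'Emery estimates. They are classical in bounded smooth convex domains \cite{LY,W}, and they pass to $H$ by exhausting it with such domains.

\begin{lemma}\label{heat}
Let $Y=\E^{-k\psi}$ be admissible, $x\in\overline H$, $r=|\cdot-x|$ and $s>0$. Then:

{\rm(a)} $P_s[\E^{\kappa r}](x)\le\exp(\kappa^2s+C\sqrt s)$ for $0\le\kappa\le2k$;

{\rm(b)} $Q_sY$ is admissible and $\E^{-C(1+s)}Y\le Q_sY\le\E^{C(1+s)}Y$;

{\rm(c)} $Q_s[\one_{r>2cs}Y](x)\le C\E^{-k^2s/2}Y(x)$;

{\rm(d)} $\displaystyle\partial_sQ_sY+k^2Q_s\big[(1-|\nabla\psi|^2)Y\big]\le\frac N{2s}Q_sY$. In particular, $s^{-N/2}Q_sY$ is nonincreasing in $s$.
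\end{lemma}

\begin{proof}
The function $h=\exp(\kappa\sqrt{r^2+s})$ satisfies $\partial_\nu h\ge0$ and $\Delta h\le(\kappa^2+\kappa N/\sqrt s)h$. This gives (a) by comparison. Assertion (b) follows from \eqref{LY}, from the bounds $Y(x)\E^{-kr}\le Y\le Y(x)\E^{kr}$, and from Jensen's inequality $P_s[\E^{-kr}]\ge1/P_s[\E^{kr}]$. For (c), use $\one_{r>2cs}\E^{kr}\le\E^{2kr-4k^2s}$ and (a).

For (d), let $v(s)=P_sY(x)$, so that $v'=\int\partial_sp_s\,Y=-\int\nabla p_s\cdot\nabla Y$. By \eqref{LY},
\[
0\le\int|\nabla\log p_s+\nabla\log Y|^2p_sY\le\Big(v'+\frac N{2s}v\Big)-2v'+k^2\int|\nabla\psi|^2p_sY ,
\]
which is the desired inequality.
\end{proof}

A positive solution $w$ of \eqref{lin} grows at most exponentially, by the Harnack inequality. Hence $Q_sw=w$. The Li--Yau inequality for $P_sw=\E^{k^2s}w$ then gives $|\nabla\log w|^2\le k^2+N/(2s)$ for all $s>0$, so $w$ is admissible. Conversely, a nonnegative function of exponential growth that is invariant under all $Q_s$ solves \eqref{lin}, and it is either positive or zero.

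\subsection{The phase of a solution}

For a solution $u$ with values in $(0,1)$, define
\[
\Xi=\phi^{-1}(u),\qquad Y=\E^{-k(\Xi+ct)},\qquad b=-\frac{\phi''}{\phi'} .
\]
Both $\Xi$ and $Y$ satisfy the Neumann condition, and \eqref{phi} gives
\begin{align}
\Xi_t&=\Delta\Xi-c+b(\Xi)\,(1-|\nabla\Xi|^2),\label{phase}\\
Y_t-\Delta Y+k^2Y&=-k\,(b(\Xi)-k)\,(1-|\nabla\Xi|^2)\,Y.\label{Yeq}
\end{align}
By the exponential behavior of $\phi$ at infinity, $b$ is bounded and
\[
b(+\infty)=\frac{c+\sqrt{c^2-4f'(0)}}2>c,\qquad b(-\infty)=\frac{c-\sqrt{c^2-4f'(1)}}2<0 .
\]
We can thus fix $\xi_0>0$ such that
\be\label{xi0}
b\ge k\ \hbox{ in }[\xi_0,+\infty),\qquad b\le k\ \hbox{ in }(-\infty,-\xi_0].
\ee
We also introduce the following average, which depends only on the values of $u$ in a bounded set:
\be\label{Msigma}
M_\sigma[u](t,x)=\E^{-k^2\sigma}\int_{H\cap\{|y-x|\le2c\sigma\}}p_\sigma(x,y)\,Y(t-\sigma,y)\,dy .
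\ee

Until the end of Section~2.3, $Y_0=\E^{-k\psi_0}$ is admissible and $u$ is the solution for $t\ge\tau_0$ with
\be\label{data}
u(\tau_0,\cdot)=\phi(\psi_0-c\tau_0),\quad\hbox{that is,}\quad Y(\tau_0,\cdot)=Y_0 .
\ee

\begin{lemma}\label{Lip}
For all $t,t'\ge\tau_0$, the function $\Xi(t,\cdot)$ is $1$-Lipschitz and $|\Xi(t,\cdot)-\Xi(t',\cdot)|\le C(1+|t-t'|)$.
\end{lemma}

\begin{proof}
Write $\langle x\rangle=\sqrt{1+|x|^2}$. For $x_1\in\overline H$, the functions
\[
\Xi(\tau_0,x_1)\pm\big(\langle x-x_1\rangle+(N+c+\|b\|_\infty)(t-\tau_0)\big)
\]
are a supersolution and a subsolution of the Neumann problem for \eqref{phase}. Composing them with $\phi$ and comparing with $u$, we get $|\Xi(t,\cdot)-\Xi(\tau_0,\cdot)|\le C(1+t-\tau_0)$. Once the Lipschitz bound is known, the same argument applies from any initial time.

Fix $o\in H$ and $t_1>\tau_0$. Let $\lambda=N+3\|b\|_\infty+1$ and $\eta(t)=\eta_0\E^{\lambda(t-\tau_0)}$, with $\eta_0>0$ so small that $\eta(t_1)\le1$. Consider
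\[
\Theta(t,x,y)=\Xi(t,x)-\Xi(t,y)-|x-y|-\eta(t)\big(\langle x-o\rangle+\langle y-o\rangle\big)
\]
in $[\tau_0,t_1]\times\overline H^2$. Its first three terms have a sum bounded from above. If $\sup\Theta>0$, the supremum is therefore attained, at a point where $t>\tau_0$ and $x\ne y$. Neither $x$ nor $y$ is on $\partial H$, since the outward normal derivative of $\Theta$ would be negative there.

The first order conditions show that $\nabla\Xi(t,x)$ and $\nabla\Xi(t,y)$ are within $\eta$ of a unit vector, so $|1-|\nabla\Xi|^2|\le3\eta$ at both points. Translating $x$ and $y$ together gives $\Delta\Xi(t,x)-\Delta\Xi(t,y)\le2N\eta$. By \eqref{phase},
\[
0\le\Theta_t\le(2N+6\|b\|_\infty-2\lambda)\eta<0,
\]
which is absurd. Hence $\Theta\le0$, and we let $\eta_0\to0$.
\end{proof}

\subsection{Two monotonicity formulas}

Fix $x_0\in\overline H$ and $t_0>\tau_0$, and set
\[
n=t_0-\tau_0,\qquad A=\E^{-kct_0},\qquad r=|\cdot-x_0| .
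\]
Thus $A$ is the value that $Y(t_0,x_0)$ takes if $u(t_0,x_0)=1/2$. For $32\le\sigma\le n$, define
\[
s_\pm(\sigma)=\sigma\pm\sigma^{4/5},\qquad G_\pm(\sigma)=Q_{s_\pm(\sigma)}[Y(t_0-\sigma,\cdot)](x_0).
\]
Notice that $\sigma/2\le s_\pm\le3\sigma/2$. In the next lemma, $\Xi$ and $Y$ are evaluated at time $t_0-\sigma$.

\begin{lemma}\label{mono}
{\rm(i)} If $\Xi(x_0)\ge\xi_0+c\sigma-k\sigma^{4/5}$, then $G_-'(\sigma)\ge-C\sigma^{-6/5}G_-(\sigma)$.

{\rm(ii)} If $Y(x_0)\le KA$ with $K\ge1$, then, for every $\ell\ge0$,
\be\label{wrong}
Q_{s_+}[\one_{\Xi>-\ell}\,Y](x_0)\le CK\E^{k\ell}\sigma^{-2}A,
\ee
and $G_+'(\sigma)\le C\sigma^{-6/5}G_+(\sigma)+CK\sigma^{-2}A$.
\end{lemma}

\begin{proof}
By \eqref{Yeq} and Duhamel's formula,
\[
G_\pm'(\sigma)=\pm\tfrac45\sigma^{-1/5}\,\partial_sQ_sY(x_0)+k\,Q_s\big[(b(\Xi)-k)(1-|\nabla\Xi|^2)Y\big](x_0),\qquad s=s_\pm(\sigma).
\]
We apply Lemma~\ref{heat}(d) to the first term, and Lemma~\ref{Lip} and \eqref{xi0} to the second one. This gives
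\be\label{Gpm}
\begin{aligned}
G_-'&\ge-C\sigma^{-6/5}G_--C\,Q_{s_-}[\one_{\Xi<\xi_0}Y](x_0),\\
G_+'&\le C\sigma^{-6/5}G_++C\,Q_{s_+}[\one_{\Xi>-\xi_0}Y](x_0).
\end{aligned}
\ee

(i) Let $s=s_-$. We may assume that $\{\Xi\le\xi_0\}$ is not empty. Its distance $R$ to $x_0$ satisfies $R\ge\Xi(x_0)-\xi_0\ge cs+k\sigma^{4/5}$. Where $\Xi<\xi_0$, we have $r\ge R$ and $\Xi\ge\xi_0-(r-R)$. For $0\le\eta\le k$, Lemma~\ref{heat}(a) therefore gives
\[
P_s[\one_{\Xi<\xi_0}\E^{-k\Xi}](x_0)\le\E^{-k\xi_0}P_s[\E^{(k+\eta)(r-R)}](x_0)\le\exp\big(-k\xi_0+(k+\eta)^2s-(k+\eta)R+C\sqrt s\big).
\]
On the segment from $x_0$ to a nearest point of $\{\Xi\le\xi_0\}$, take the point $y$ with $|y-x_0|=cs$. Then $\Xi(y)\le\xi_0+R-cs$. By \eqref{Har} and Lemma~\ref{heat}(b),
\[
P_s[\E^{-k\Xi}](x_0)\ge C^{-1}s^{-N/2}\E^{-k^2s-k\Xi(y)}\ge C^{-1}s^{-N/2}\exp(-k\xi_0+k^2s-kR).
\]
The ratio of the two integrals is at most $Cs^{N/2}\exp(\eta^2s-\eta(R-cs)+C\sqrt s)$. With $\eta=k\sigma^{4/5}/(2s)$, this is at most $C\sigma^{N/2}\exp(-k^2\sigma^{3/5}/4+C\sqrt\sigma)\le C\sigma^{-6/5}$. We conclude by \eqref{Gpm}.

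(ii) Let $s=s_+$. The hypothesis reads $\E^{-k\Xi(x_0)}\le K\E^{-kc\sigma}$. For $0\le\eta\le k$, it implies
\[
\one_{\Xi>-\ell}\,\E^{-k\Xi}\le\E^{k\ell}\E^{-(k-\eta)\Xi}\le K\E^{k\ell}\E^{(k-\eta)(r-c\sigma)} .
\]
Since $Y=A\E^{kc\sigma}\E^{-k\Xi}$, Lemma~\ref{heat}(a) bounds the left side of \eqref{wrong} by
\[
K\E^{k\ell}A\exp\big(\eta^2s-c\eta(s-\sigma)+C\sqrt s\big).
\]
With $\eta=k\sigma^{4/5}/s$, the exponent is at most $-k^2\sigma^{3/5}/2+C\sqrt\sigma$. This proves \eqref{wrong}. The last assertion follows by taking $\ell=\xi_0$ in \eqref{Gpm}.
\end{proof}

We can now compare the nonlinear and linear evolutions, with errors that do not depend on the length $n$ of the time interval.

\begin{proposition}\label{compare}
For every $\Lambda\ge1$ there are $C_\Lambda$ and $\sigma_\Lambda\ge32$, depending only on $\Lambda$, $N$ and $f$, with the following property. If
\be\label{hyp}
Q_sY_0(x_0)\le\Lambda A\quad\hbox{for all }0\le s\le n,
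\ee
then, for $\sigma_\Lambda\le\sigma\le n$,
\begin{align}
Y(t_0-\sigma,x_0)&\le C_\Lambda A,\label{L1}\\
M_\sigma[u](t_0,x_0)\le Q_\sigma[Y(t_0-\sigma,\cdot)](x_0)&\le\E^{C\sigma^{-1/5}}\,Q_{s_-(n)}Y_0(x_0),\label{L2}\\
Q_{s_+(n)}Y_0(x_0)&\le\E^{C\sigma^{-1/5}}\big(G_+(\sigma)+C_\Lambda\sigma^{-1}A\big),\label{L3}\\
Q_{s_+(n)}Y_0(x_0)&\le\E^{C\sigma^{-1/5}}\big(M_\sigma[u](t_0,x_0)+C_\Lambda\sigma^{-1}A\big).\label{L4}
\end{align}
\end{proposition}

\begin{proof}
{\it Step 1: proof of \eqref{L1}.} Let $K>1$ and $\sigma_*=(\xi_0+k^{-1}\log(K\Lambda))/c$. We have $Y(\tau_0,x_0)\le\Lambda A$. Suppose that $Y(\cdot,x_0)$ reaches the value $K\Lambda A$, for the first time at some $t_*\le t_0-\sigma_*$. Then, for $\tau_0\le t\le t_*$,
\[
\Xi(t,x_0)\ge c(t_0-t)-k^{-1}\log(K\Lambda)\ge\xi_0+c(t_*-t).
\]
Hence Lemma~\ref{mono}(i) applies to the function $G_-$ defined with $t_*$ in place of $t_0$. If $t_*-\tau_0\ge32$, Lemmas~\ref{heat}(b) and~\ref{Lip} and the integrability of $\sigma^{-6/5}$ give
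\[
K\Lambda A=Y(t_*,x_0)\le CG_-(32)\le CG_-(t_*-\tau_0)\le C\Lambda A,
\]
where the last inequality is \eqref{hyp}. If $t_*-\tau_0<32$, Lemma~\ref{Lip} alone gives $K\Lambda A\le C\Lambda A$. Both cases are impossible for a large $K$ depending only on $N$ and $f$. This proves \eqref{L1} for $\sigma\ge\sigma_*$.

{\it Step 2: proof of the other inequalities.} By \eqref{L1}, the hypotheses of both parts of Lemma~\ref{mono} hold in $[\sigma_\Lambda,n]$ if $\sigma_\Lambda$ is large. Integrating from $\sigma$ to $n$, we obtain \eqref{L3} and
\[
G_-(\sigma)\le\E^{C\sigma^{-1/5}}Q_{s_-(n)}Y_0(x_0).
\]
By Lemma~\ref{heat}(d),
\[
\E^{-C\sigma^{-1/5}}G_+(\sigma)\le Q_\sigma[Y(t_0-\sigma,\cdot)](x_0)\le\E^{C\sigma^{-1/5}}G_-(\sigma).
\]
This gives \eqref{L2}. It also gives \eqref{L4}, because the middle term exceeds $M_\sigma[u](t_0,x_0)$ by at most $C_\Lambda\sigma^{-1}A$, by Lemma~\ref{heat}(c) and \eqref{L1}.
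\end{proof}

\subsection{Construction of the fronts}

We recall a standard spreading result \cite{AW,BL}. For some $R_1>0$ there is a continuous nonincreasing function $\beta:[0,+\infty)\to[0,1)$, with $\beta(0)>\theta$ and $\beta=0$ in $[R_1,+\infty)$, such that $\beta(|x|)$ solves $\Delta\beta+f(\beta)=0$ for $|x|<R_1$. The solution $V(t,|x|)$ in $\R^N$ with initial value $\beta(|x|)$ is radially nonincreasing, and it tends to $1$ locally uniformly as $t\to+\infty$. For $y\in\overline H$, the function $V(t,|x-y|)$ is a subsolution in $H$. Thus every solution $u$ in $H$ satisfies
\be\label{spread}
u(t,\cdot)\ge\beta(|\cdot-y|)\ \Longrightarrow\ u(t+s,x)\ge V(s,|x-y|)\ \hbox{ for all }s\ge0,\ x\in\overline H .
\ee

\begin{definition}
An entire solution $0<u<1$ in $H$ is attached to a positive solution $w=\E^{-k\psi}$ of \eqref{lin} if the following two properties hold.

{\rm(A1)} For every $\varepsilon>0$ there is $C_\varepsilon$ such that $u(t,x)\le\varepsilon$ if $ct-\psi(x)\le-C_\varepsilon$, and $u(t,x)\ge1-\varepsilon$ if $ct-\psi(x)\ge C_\varepsilon$.

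{\rm(A2)} For every $\Lambda>0$, $M_\sigma[u](t,x)/w(x)\to1$ as $\sigma\to+\infty$, uniformly in $\{|ct-\psi(x)|\le\Lambda\}$.
\end{definition}

By (A1), such a solution is an incoming front, with $t_\varepsilon=+\infty$.

\begin{proposition}\label{exist}
Let $w=\E^{-k\psi}$ be a positive solution of \eqref{lin}, and let $u^\tau$ be the solution equal to $\phi(\psi-c\tau)$ at time $\tau$. Every locally uniform limit $u$ of $u^\tau$ along a sequence $\tau\to-\infty$ is attached to $w$, with constants $C_\varepsilon$ depending only on $\varepsilon$, $N$ and $f$.
\end{proposition}

\begin{proof}
Such limits exist by parabolic estimates. Fix $x_0$ and let $t_0=\psi(x_0)/c$. Then $Q_sw(x_0)=w(x_0)=A$ for all $s$, so Proposition~\ref{compare} applies to $u^\tau$ with $\Lambda=1$. By \eqref{L1}, $\Xi(t,x_0)\ge\psi(x_0)-ct-C$ for $\tau\le t\le t_0-\sigma_1$. This gives the first half of (A1).

Choose $\ell>0$ such that $\phi(R_1-\ell)\ge\beta(0)$, and then a large $\sigma$ depending only on $N$ and $f$. By \eqref{L3}, $G_+(\sigma)\ge A/2$. By \eqref{wrong}, \eqref{L1} and Lemma~\ref{heat}(c), each of the sets $\{\Xi>-\ell\}$ and $\{r>2cs_+\}$ contributes at most $A/8$ to $G_+(\sigma)$. Hence there is a point $y$ with $|y-x_0|\le3c\sigma$ and $\Xi(t_0-\sigma,y)\le-\ell$. By Lemma~\ref{Lip}, $u^\tau(t_0-\sigma,\cdot)\ge\beta(|\cdot-y|)$, and \eqref{spread} gives the second half of (A1).

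In particular, $0<u<1$ by the strong maximum principle, so $M_\sigma[u^\tau]\to M_\sigma[u]$. Finally, if $|ct_0-\psi(x_0)|\le\Lambda$, then $\E^{-k\Lambda}\le w(x_0)/A\le\E^{k\Lambda}$, and (A2) follows from \eqref{L2} and \eqref{L4}.
\end{proof}

\section{Positive solutions of the linear problem}

This section is devoted to Theorem~\ref{th-lin}. We assume that $o=0$, and $C$ still depends only on $N$ and $f$. The idea is that the probability measure $\E^{-k^2t}p_t(0,y)w(y)\,dy/w(0)$, rescaled by the factor $1/t$, converges to a measure carried by $c\Sigma(H)$, and that this limit determines $w$.

\subsection{The rescaled heat kernel}

We need a slightly more general setting. Let $Y$ be admissible, with $Q_sY$ nondecreasing in $s$. Fix $x\in\overline H$ and $S\ge1$. For $0<t\le S$, set
\[
Z^t=Q_{S-t}Y,\qquad \pi_t(dy)=\frac{\E^{-k^2t}p_t(x,y)Z^t(y)}{Z^0(x)}\,dy,\qquad z=\frac{y-x}t .
\]
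Then $\pi_t$ is a probability measure, and we write $\EE_t$ for its expectation. If $Y=w$ solves \eqref{lin}, then $Z^t=w$, and we take $S=+\infty$.

\begin{lemma}\label{transport}
For $1\le t\le S$,
\be\label{moments}
\begin{gathered}
\EE_t\log Z^t\ge\log Z^0(x)+2k^2t-C\log 2t,\\
\EE_t|z|\ge c-C\frac{\log2t}t,\qquad \EE_t|z|^2\le c^2+C\frac{\log2t}t .
\end{gathered}
\ee
Moreover, there is a function $\omega\ge0$ such that
\be\label{omega}
\omega(t)^2\le C\frac{\log2t}t,\qquad \int_1^t\omega^2\le C\log2t,
\ee
and such that, for $1\le t\le t'\le S$, every $1$-Lipschitz function $F$ and every $z_0\in\R^N$,
\be\label{cauchy}
|\EE_tF(z)-\EE_{t'}F(z)|\le\omega(t),\qquad
\big|(\EE_t|z-z_0|^2)^{1/2}-(\EE_{t'}|z-z_0|^2)^{1/2}\big|\le\omega(t).
\ee
\end{lemma}

\begin{proof}
Since $\partial_tZ^t=k^2Z^t-\Delta Z^t$, the density of $\pi_t$ satisfies
\[
\partial_t\pi_t+\mathrm{div}(\pi_t\mathbf v)=0,\qquad \mathbf v=\nabla\log Z^t-\nabla_y\log p_t,
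\]
and $\mathbf v\cdot\nu=0$ on $\partial H$. Integration by parts gives
\[
a:=\EE_t[\partial_t\log p_t]=\EE_t\Big[\frac{\Delta Z^t}{Z^t}\Big]=-\EE_t[\nabla\log p_t\cdot\nabla\log Z^t]=k^2+\partial_S\log Q_SY(x).
\]
By the monotonicity of $Q_sY$ and Lemma~\ref{heat}(d), $k^2\le a\le k^2+N/(2t)$. Also $\EE_t|\nabla\log p_t|^2\le a+N/(2t)$ by \eqref{LY}, and $|\nabla\log Z^t|\le k$. Expanding $\EE_t|\mathbf v|^2$ and $\EE_t|\nabla\log p_t+\nabla\log Z^t|^2\ge0$, we find
\[
\EE_t|\mathbf v|^2\le c^2+\frac{2N}t,\qquad \EE_t|\nabla\log Z^t|^2\ge k^2-\frac N{2t} .
\]
Next,
\[
\frac d{dt}\EE_t\log Z^t=k^2-a+\EE_t[\mathbf v\cdot\nabla\log Z^t]=k^2+\EE_t|\nabla\log Z^t|^2\ge\max\Big(0,2k^2-\frac N{2t}\Big).
\]
This proves the first inequality of \eqref{moments}. The second one follows, because $Z^t(y)\le Z^0(x)\E^{k|y-x|}$.

Let $B(t)=t(\EE_t|z|^2-c^2)$ and $g(t)^2=\EE_t|\mathbf v-z|^2$. Since $\frac d{dt}\EE_t|y-x|^2=2t\,\EE_t[\mathbf v\cdot z]$, we have
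\[
g^2+B'=\EE_t|\mathbf v|^2-c^2\le\frac{2N}t .
\]
Now $B(1)\le C$ by Lemma~\ref{heat}(a), and $B(t)\ge-C\log2t$ by the lower bound on $\EE_t|z|$. Integrating from $1$ to $t$ yields the third inequality of \eqref{moments}, together with $\int_1^tg^2\le C\log2t$.

Set $g=0$ beyond $S$ and $\omega(t)=\int_t^\infty g(s)\,ds/s$. The identity
\[
\frac d{dt}\EE_tF(z)=\frac1t\EE_t[\nabla F(z)\cdot(\mathbf v-z)],
\]
applied to a Lipschitz function and to $|z-z_0|^2$, gives \eqref{cauchy} by the Cauchy--Schwarz inequality. Finally,
\[
\omega(t)^2\le2t^{-1/2}\int_t^\infty g(s)^2s^{-1/2}ds,\qquad
\int_1^t\omega^2\le4\int_1^\infty g(s)^2\min\big(1,\sqrt{t/s}\big)\,ds,
\]
and \eqref{omega} follows from the bound on $\int_1^tg^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-lin}}

Let $\mathcal K$ be the set of positive solutions of \eqref{lin} with $w(0)=1$. It is convex, and it is compact for locally uniform convergence. If $w$ is an extreme point of $\mathcal K$, every nonnegative solution below $w$ is a multiple of $w$.

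{\it Step 1: the limit law.} Let $w\in\mathcal K$ and $x\in\overline H$. By \eqref{omega} and \eqref{cauchy}, the law of $z$ under $\pi_t$ converges to a probability measure $\mathcal L_{w,x}$, at a rate independent of $w$ and $x$. Since $z\in(\overline H-x)/t$, the limit is carried by the cone generated by $\Sigma(H)$. By \eqref{moments}, $\int|z|\,d\mathcal L_{w,x}\ge c$ and $\int|z|^2d\mathcal L_{w,x}\le c^2$. Hence $\mathcal L_{w,x}$ is carried by $c\Sigma(H)$. The map $w\mapsto\mathcal L_w:=\mathcal L_{w,0}$ is affine and weakly continuous on $\mathcal K$, as a uniform limit of such maps.

{\it Step 2: if $w$ is extreme, then $\mathcal L_w$ is a Dirac mass.} For a Lipschitz function $0\le F\le1$, let
\[
w_F(x)=w(x)\int F\,d\mathcal L_{w,x}=\lim_{t\to+\infty}Q_t[F(\cdot/t)\,w](x).
\]
Then $0\le w_F\le w$. By dominated convergence and \eqref{moments},
\[
Q_sw_F=\lim_{t\to+\infty}Q_{t+s}[F(\cdot/t)\,w]=w_F .
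\]
So $w_F$ is a multiple of $w$, which means that $\mathcal L_{w,x}$ does not depend on $x$. Let $\bar z$ be its mean.

Write $\pi_t^x$ to indicate the base point. The semigroup property gives $\pi_{2t}^0=\int\pi_t^x\,d\pi_t^0(x)$. Expand $|y|^2=|x|^2+2x\cdot(y-x)+|y-x|^2$ in this formula. By \eqref{moments} and the uniform rate of Step~1,
\[
4c^2t^2=c^2t^2+2|\bar z|^2t^2+c^2t^2+o(t^2)\quad\hbox{as }t\to+\infty .
\]
Thus $|\bar z|=c$, and a probability measure on the sphere of radius $c$ with such a mean is a Dirac mass.

{\it Step 3: every direction occurs.} Let $e\in\Sigma(H)$ and $Y(y)=\E^{ke\cdot y}$. Since $e\cdot\nu\le0$ on $\partial H$, the function $Y$ is a subsolution of \eqref{lin}. Hence $Q_sY$ is nondecreasing in $s$, and $0\le\partial_s\log Q_sY\le N/(2s)$. It follows that every sequence $S\to+\infty$ has a subsequence along which $Q_{S-t}Y/Q_SY(0)$ converges locally uniformly, for every fixed $t$, to a function $w$ independent of $t$. This function is admissible and invariant under all $Q_s$, so $w\in\mathcal K$.

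Apply Lemma~\ref{transport} with $x=0$. Since $Z^0(0)\ge1$, \eqref{moments} at $t=S$ gives $\EE_S[e\cdot z]\ge c-o(1)$ and $\EE_S|z|^2\le c^2+o(1)$. Hence $\EE_S|z-ce|^2\to0$. By \eqref{omega} and \eqref{cauchy}, the measures $\pi_t$ associated with $w$ satisfy $\EE_t|z-ce|^2\le C t^{-1}\log2t$. Therefore $\mathcal L_w=\delta_{ce}$.

{\it Step 4: two extreme points $w_1,w_2$ with $\mathcal L_{w_1}=\mathcal L_{w_2}=\delta_{ce}$ are equal.} Write $w_i=\E^{-k\psi_i}$ and $\chi_i(y)=\psi_i(y)+e\cdot y$. Then $\chi_i(0)=0$, and $\chi_i$ is nondecreasing in the direction $e$. Let $\pi^i_t$, $\EE^i_t$ and $\omega_i$ correspond to $w_i$ and $x=0$. Letting $t'\to+\infty$ in \eqref{cauchy} and using \eqref{moments}, we get
\be\label{conc}
\EE^i_t|y-cte|^2\le t^2\omega_i(t)^2 .
\ee
By the parallelogram identity, \eqref{moments} and \eqref{omega},
\[
\EE^i_t\Big|y-\frac{ct}2e\Big|^2=\frac12\EE^i_t|y|^2+\frac12\EE^i_t|y-cte|^2-\frac{c^2t^2}4\le\frac{c^2t^2}4+Ct\log2t .
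\]
Moreover $\EE^i_t\psi_i\le-ct+C\log2t$ by \eqref{moments}. Averaging the inequality $\psi_i(cte/2)\le\psi_i(y)+|y-cte/2|$, we deduce that
\be\label{chi}
0\le\chi_i(se)\le C\log(2+s)\quad\hbox{for all }s\ge0 .
\ee

Consider the nonnegative function
\[
J(t)=\sum_{i=1}^2\Big(t\,\omega_i(t)^2+\chi_i(2cte)-\chi_i(cte/2)\Big).
\]
By \eqref{omega} and \eqref{chi}, $\int_1^SJ(t)\,dt/t\le C\log2S$ for all $S\ge1$, since the integral of the differences telescopes. Hence $J(t)\le C_1$ for some constant $C_1$ and arbitrarily large $t$. For such $t$, let
\[
O_t=\{y\in H:|y-cte|^2\le2C_1t\}.
\]
By \eqref{conc}, $\pi_t^i(O_t)\ge1/2$. For $y\in O_t$, compare $\psi_i(y)$ with $\psi_i(cte/2)$ and $\psi_i(2cte)$ by the Lipschitz bound. As the component of $y$ orthogonal to $e$ is $O(\sqrt t)$, we get
\[
\chi_i(cte/2)-C\le\chi_i(y)\le\chi_i(2cte)+C .
\]
Thus $\log(w_1/w_2)$ has oscillation at most $C$ in $O_t$. But $d\pi_t^1=(w_1/w_2)\,d\pi_t^2$, and both measures give $O_t$ a mass between $1/2$ and $1$. Therefore $1/C\le w_1/w_2\le C$ in $O_t$, and
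\[
Q_t[\min(w_1,w_2)](0)\ge1/C
\]
for arbitrarily large $t$. The function $Q_t[\min(w_1,w_2)]$ is nonincreasing in $t$. Its limit is consequently a positive solution below both $w_1$ and $w_2$. It is a multiple of each of them, so $w_1=w_2$.

{\it Step 5: conclusion.} For $e\in\Sigma(H)$, the set $\{w\in\mathcal K:\mathcal L_w=\delta_{ce}\}$ is a closed face of $\mathcal K$, nonempty by Step~3. By Step~4 and the Krein--Milman theorem, it is a single point $w_e$. In particular, the limit in Step~3 does not depend on the subsequence. The map $e\mapsto w_e$ is continuous, because $\mathcal K$ is compact and $w\mapsto\mathcal L_w$ is continuous.

The functions $w_\mu$, with $\mu$ a probability measure, form a compact convex subset of $\mathcal K$. It contains all the extreme points by Step~2, so it equals $\mathcal K$. Finally $\mathcal L_{w_\mu}=\int\delta_{ce}\,d\mu(e)$, so $w_\mu$ determines $\mu$. Theorem~\ref{th-lin} follows by homogeneity. \hfill$\Box$

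\section{Uniqueness of transition fronts}

From now on, constants may depend on the domain and on the solutions under consideration.

\subsection{Preliminaries}

In this subsection, $D$ is any domain with convex branches. It will later be $\Omega$ or one of the $H_i$. Fix $C^2$ functions $0\le\zeta_i\le1$ on $\overline D$ such that $\partial_\nu\zeta_i=0$, $\zeta_i=1$ in $\overline{H_i}\setminus B_{L+2}$ and $\zeta_i=0$ outside $\overline{H_i}\setminus B_{L+1}$. Extend $f$ affinely outside $[0,1]$, and choose $\gamma>0$ and $\delta\in(0,1/4)$ such that
\[
f'\le-\gamma\quad\hbox{in }(-\infty,2\delta]\cup[1-2\delta,+\infty).
\]

We use two standard facts. The first one will be called the \emph{tail principle}. If $z$ is bounded in $(-\infty,t_1]\times\overline D$, and if $z_t-\Delta z+\gamma z\le0$ and $\partial_\nu z\le0$ wherever $z>0$, then $z\le0$. Indeed, the maximum principle gives $z(t,\cdot)\le\E^{-\gamma(t-\tau)}\|z\|_\infty$ for all $\tau<t$.

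The second one is compactness. For an entire solution $u$ and points $(t_j,x_j)$, a subsequence of the translates $u(\cdot+t_j,\cdot+x_j)$ converges in $C^{1,2}_{loc}$, up to the boundary, to an entire solution in a limit domain. This domain is smooth, and it is convex if $D$ is convex or $|x_j|\to+\infty$. If $u$ is an incoming front and $(t_j)$ is bounded from above, the limit inherits \eqref{P}, with other constants. In particular, a limit with values in $(0,1)$ is neither stationary nor time-periodic for $t\le0$.

\begin{lemma}\label{sliding}
Let $u$ and $v$ be entire solutions in $D$, and let $t_1\le+\infty$. Assume that, for all large $h$ and all $t\le t_1$, $u(t-h,x)\ge\delta$ implies $v(t,x)\ge1-\delta$. Then one of the following holds:

{\rm(a)} $u(t-h,\cdot)\le v(t,\cdot)$ for all $h\ge0$ and $t\le t_1$;

{\rm(b)} there are $h_*>0$ and points $(t_j,x_j)$, with $t_j\le t_1$ and $\delta\le v(t_j,x_j)\le1-\delta$, such that $u(\cdot+t_j-h_*,\cdot+x_j)$ and $v(\cdot+t_j,\cdot+x_j)$ have the same limit for $t\le0$.
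\end{lemma}

\begin{proof}
Let $h$ be large. Wherever $u(t-h,x)>v(t,x)$, both values lie in $[0,\delta]$ or both lie in $[1-\delta,1]$. By the tail principle, $u(t-h,\cdot)\le v(t,\cdot)$ for $t\le t_1$. Let $h_*\ge0$ be the least number such that this inequality holds for all $h\ge h_*$, and suppose that $h_*>0$.

Assume that $v(t,x)-u(t-h_*,x)$ has a positive lower bound in $\{t\le t_1,\ \delta\le v\le1-\delta\}$. Since $u_t$ is bounded, for $h$ close to $h_*$ the inequality $u(t-h,x)>v(t,x)$ can then hold only with both values in $[0,2\delta]$ or both in $[1-\delta,1]$. The tail principle contradicts the minimality of $h_*$. Hence this difference tends to $0$ along a sequence of points of that set. The strong maximum principle and the Hopf lemma, applied to the limits of the translates, give (b).
\end{proof}

\begin{lemma}\label{basic}
Let $u$ be an incoming front in $D$. Then $u_t>0$. Moreover, there are $t_1\in\R$ and $\kappa,\gamma'>0$ such that, for $t\le t_1$,
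\be\label{nondeg}
u_t\ge\kappa\ \hbox{ wherever }\delta\le u\le1-\delta,\qquad u+|\nabla u|\le C\E^{\gamma't}\ \hbox{ in }\overline D\cap B_{L+2}.
\ee
\end{lemma}

\begin{proof}
Fix $o\in D$ and a real number $t_1\le t_\delta$ such that $u(t_1,o)<\delta$. Apply Lemma~\ref{sliding} with $v=u$. Case (b) would produce a time-periodic limit, which is excluded. Hence $u_t\ge0$ for $t\le t_1$, and $u_t>0$ everywhere by the maximum principle. If the first inequality of \eqref{nondeg} failed for every $\kappa>0$, some limit of translates would be stationary by the strong maximum principle. This is excluded as well.

Consequently $|\nabla u|<C_1u_t$ on $\{u=\delta,\ t\le t_1\}$, for some $C_1$. Along a path traveled at speed $1/C_1$, the function $u$ cannot cross the level $\delta$ downwards before time $t_1$. Therefore $u(t,x)<\delta$ whenever $C_1d_D(x,o)\le t_1-t$.

Let $\rho=\sum_i\zeta_i\langle x-o_i\rangle$. By the convexity of the branches, $\partial_\nu\rho\ge0$ and $d_D(\cdot,o)\le\rho+C$. Also $\nabla\rho$ and $\Delta\rho$ are bounded. For some $a>0$ and all sufficiently negative $t$, we thus have $u<\delta$, and hence $u_t-\Delta u+\gamma u\le0$, in $[2t,t]\times\{\rho\le a|t|\}$. For small $\eta>0$, comparison in this set gives
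\[
u(t',x)\le\E^{-\gamma(t'-2t)}+\E^{\eta(\rho(x)-a|t|)} .
\]
Taking $t'=t$ and using parabolic estimates, we get the second inequality of \eqref{nondeg}.
\end{proof}

The next lemma is the argument of Fife and McLeod \cite{FM}.

\begin{lemma}\label{FM}
Let $t_1\le+\infty$, and let $0\le v\le1$ be of class $C^{1,2}$ for $t\le t_1$ and $x\in\overline D$. Assume that $\partial_\nu v=0$, that $0\le v_t\le C$, and that $v_t\ge\kappa>0$ wherever $\delta\le v\le1-\delta$.

{\rm(a)} If $v$ solves \eqref{eq}, there is $\omega_0>0$ such that, for $0<\varepsilon\le\delta$ and every solution $u$ defined for $t\ge\tau$,
\[
\pm(u-v)(\tau,\cdot)\le\varepsilon\ \Longrightarrow\ \pm\big(u(t,\cdot)-v(t\pm\omega_0\varepsilon,\cdot)\big)\le\varepsilon\E^{-\gamma(t-\tau)}\ \hbox{ for }\tau\le t\le t_1-\omega_0\varepsilon .
\]
In particular, an entire solution $u$ such that $u-v\to0$ uniformly as $t\to-\infty$ coincides with $v$.

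{\rm(b)} If $|v_t-\Delta v-f(v)|\le C\E^{\gamma't}$ with $\gamma'>0$, there is an entire solution $u$ such that $u-v\to0$ uniformly as $t\to-\infty$.
\end{lemma}

\begin{proof}
Let $v^\pm(t,x)=v(t\pm h(t),x)\pm q(t)$, where $h'\ge0$ and $0\le q\le\delta$. Let $R$ be the value of $|v_t-\Delta v-f(v)|$ at time $t\pm h(t)$. Distinguishing whether or not $v\in[\delta,1-\delta]$, we find
\[
\pm\big(v^\pm_t-\Delta v^\pm-f(v^\pm)\big)\ge q'-R+\min\big(\gamma q,\ \kappa h'-\|f'\|_\infty q\big).
\]
For (a), take $q=\varepsilon\E^{-\gamma(t-\tau)}$ and $h=\omega_0(\varepsilon-q)$, with $\omega_0=(\gamma+\|f'\|_\infty)/(\kappa\gamma)$. The right side is then nonnegative, and comparison gives the estimate. The last assertion follows by letting $\tau\to-\infty$ and then $\varepsilon\to0$.

For (b), take $q=C'\E^{\gamma't}$ and $h=(\gamma+\|f'\|_\infty)q/(\kappa\gamma')$, with $C'$ large and $t$ sufficiently negative. The right side is again nonnegative. The solutions equal to $v$ at time $-j$ stay between $v^-$ and $v^+$, and a subsequence converges to the required $u$.
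\end{proof}

\subsection{Fronts in a convex domain}

In this subsection, $H$ is an unbounded smooth convex domain. Recall that $\partial_\nu|\nabla u|^2\le0$ on $\partial H$ for every $C^2$ function $u$ with $\partial_\nu u=0$.

\begin{lemma}\label{rigid}
Let $v$ be an entire solution in $H$ with $v_t\ge\lambda|\nabla v|$ for $t\le0$, where $\lambda>0$. Assume that $v_t=\lambda|\nabla v|>0$ at some point $(0,x_*)$. Then $H$ is invariant under the translations parallel to some unit vector $e$, and $v=\Phi(x\cdot e-\lambda t)$ for a nonincreasing function $\Phi$.
\end{lemma}

\begin{proof}
Let $e=-\nabla v(0,x_*)/|\nabla v(0,x_*)|$. The function $z=v_t+\lambda e\cdot\nabla v$ is nonnegative for $t\le0$, solves $z_t-\Delta z=f'(v)z$ in $H$, and vanishes at $(0,x_*)$. If $z\not\equiv0$ for $t\le0$, the strong maximum principle and the Hopf lemma give $x_*\in\partial H$ and $\partial_\nu z(0,x_*)<0$. However, $\partial_\nu z=-\lambda\partial_\nu|\nabla v|\ge0$ at that point. Thus $z\equiv0$ for $t\le0$.

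It follows that $\lambda|\nabla v|\le v_t=-\lambda e\cdot\nabla v$, so $\nabla v=-\lambda^{-1}v_t\,e$. Since $v_t>0$ by the strong maximum principle, the boundary condition gives $e\cdot\nu=0$ on $\partial H$. The conclusion follows for $t\le0$, and then for all $t$ by uniqueness for the Cauchy problem.
\end{proof}

\begin{lemma}\label{harnack}
Let $u$ be an incoming front in $H$. Then $c|\nabla u|\le u_t$ in $\R\times\overline H$. Moreover, for every $\varepsilon>0$, $u_t$ has a positive lower bound in $\{\varepsilon\le u\le1-\varepsilon\}$.
\end{lemma}

\begin{proof}
Let $t_1$ be as in Lemma~\ref{basic}. Let $\lambda>0$ be the minimum of $c$ and of the infimum of $u_t/|\nabla u|$ over $\{t\le t_1,\ \delta\le u\le1-\delta\}$. Wherever $z=\lambda|\nabla u|-u_t$ is positive, it satisfies $z_t-\Delta z\le f'(u)z$ and $\partial_\nu z\le0$. Hence $z\le0$ for $t\le t_1$ by the tail principle, and for all $t$ by the maximum principle.

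If $\lambda<c$, take a limit of translates along a minimizing sequence. By Lemma~\ref{rigid}, it is of the form $\Phi(x\cdot e-\lambda t)$. Since it inherits \eqref{P}, we have $\Phi(-\infty)=1$ and $\Phi(+\infty)=0$. The uniqueness of the speed gives $\lambda=c$, a contradiction. This proves the first assertion.

Suppose now that $\varepsilon\le u(t_j,x_j)\le1-\varepsilon$ and $u_t(t_j,x_j)\to0$. The limit of the translates is stationary, hence constant by the first assertion, hence equal to $\theta$. Let $s_j<t_j$ be such that $u(s_j,x_j)=\theta/2$. Then $t_j-s_j\to+\infty$. A limit $v$ of $u(\cdot+s_j,\cdot+x_j)$ satisfies $v(0,0)=\theta/2$, $v(t,0)\le\theta$ for all $t$, and $v_t\ge c|\nabla v|$. It follows that $v(0,x)\le v(|x|/c,0)\le\theta$. Integrating by parts over the limit domain at time $0$, we get
\[
0\le\int(v_t-c|\nabla v|)\,\E^{-c|x|}dx\le\int f(v)\,\E^{-c|x|}dx<0,
\]
which is absurd.
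\end{proof}

\begin{proposition}\label{attached}
Every incoming front $u$ in $H$ is attached to some positive solution of \eqref{lin}.
\end{proposition}

\begin{proof}
By Lemma~\ref{harnack}, the equation $u(T_\lambda(x),x)=\lambda$ defines, for each $\lambda\in(0,1)$, a $C^1$ function $T_\lambda$ with $|\nabla T_\lambda|\le1/c$. The differences $T_\lambda-T_{\lambda'}$ are bounded, and Lemma~\ref{FM}(a) applies to $u$ with $t_1=+\infty$. Set
\[
T=T_{1/2},\qquad W=\E^{-kcT}.
\]
The function $W$ is admissible. All the constants below are independent of the point $x_0$.

{\it Step 1: there is $K$ such that $Q_sW\le KW$ for all $s\ge0$.} There is $C_1$ such that
\be\label{below}
\phi(cT-c\tau)\le u(\tau+C_1,\cdot)+\delta\quad\hbox{for all }\tau\in\R .
\ee
Suppose that $Q_sW(x_0)$ reaches the value $KW(x_0)$, for the first time at $s=S$. By Lemma~\ref{heat}(b), $S$ is large if $K$ is large. Define $t_0$, $n$ and $\tau_0$ by
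\[
A=\E^{-kct_0}=KW(x_0),\qquad s_+(n)=S,\qquad \tau_0=t_0-n .
\]
Let $\tilde u$ be the solution given by \eqref{data} with $Y_0=W$. Proposition~\ref{compare} applies to it with $\Lambda=1$. For a large $\sigma$ depending only on $N$ and $f$, \eqref{L4} gives $M_\sigma[\tilde u](t_0,x_0)\ge A/2$. By Lemma~\ref{heat}(b), $\tilde u(t_0-\sigma,x_0)\ge\delta_1$ for some $\delta_1>0$ depending only on $N$ and $f$. On the other hand, \eqref{below} and Lemma~\ref{FM}(a) give
\[
\tilde u(t_0-\sigma,x_0)\le u(t_0-\sigma+C_1+\omega_0\delta,x_0)+\delta\E^{-\gamma(n-\sigma)} .
\]
If $K$ is large, the last term is less than $\delta_1/2$, and therefore $T(x_0)\le t_0+C$. Since $K=\E^{kc(T(x_0)-t_0)}$, this is impossible for large $K$.

{\it Step 2: definition of $w$.} The averages $S^{-1}\int_0^SQ_sW\,ds$ are admissible and bounded by $KW$. Along a sequence $S_j\to+\infty$, they converge locally uniformly to a function $w$ with $0\le w\le KW$. By dominated convergence, $Q_sw=w$ for all $s$, so $w$ solves \eqref{lin}. Integrating Lemma~\ref{heat}(d) and using Step~1, we also get
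\be\label{flat}
k^2\int_1^SQ_s\big[(1-c^2|\nabla T|^2)W\big]\,ds\le K\Big(1+\frac N2\log S\Big)W .
\ee

{\it Step 3: two approximations of $u$.} Fix $\varepsilon\in(0,\delta]$ and let
\[
\psi^+=\min_{\varepsilon\le\lambda\le1-\varepsilon}\big(cT_\lambda+\phi^{-1}(\lambda)\big),\qquad
\psi^-=\max_{\varepsilon\le\lambda\le1-\varepsilon}\big(cT_\lambda+\phi^{-1}(\lambda)\big),\qquad W^\pm=\E^{-k\psi^\pm}.
\]
The functions $W^\pm$ are admissible, and $W^-\le W\le W^+\le C_\varepsilon W$. We have
\be\label{sandwich}
\phi(\psi^--c\tau)-\varepsilon\le u(\tau,\cdot)\le\phi(\psi^+-c\tau)+\varepsilon\quad\hbox{for all }\tau\in\R .
\ee
To check this at a point $x$, use the level $\lambda\in[\varepsilon,1-\varepsilon]$ closest to $u(\tau,x)$.

If $c|\nabla T(x_j)|\to1$, then every limit of $u(\cdot+T(x_j),\cdot+x_j)$ is a planar front $\phi(x\cdot e-ct)$, by Lemmas~\ref{rigid} and~\ref{harnack}. Hence $\psi^-(x_j)-\psi^+(x_j)\to0$. Thus, for every $\eta>0$, there is $C_{\varepsilon,\eta}$ such that
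\[
W^+-W^-\le\big(\eta+C_{\varepsilon,\eta}(1-c^2|\nabla T|^2)\big)W .
\]
By Step~1 and \eqref{flat}, $S^{-1}\int_0^SQ_s[W^+-W^-]\,ds\to0$ pointwise. The averages of $Q_sW^\pm$ over $[0,S_j]$ therefore tend to $w$, and
\be\label{liminf}
\liminf_{s\to+\infty}Q_sW^+(x_0)\le w(x_0)\le\limsup_{s\to+\infty}Q_sW^-(x_0)\quad\hbox{for every }x_0\in\overline H .
\ee

{\it Step 4: conclusion.} Let $u^\pm$ be the solutions given by \eqref{data} with $Y_0=W^\pm$, and let $h=\omega_0\varepsilon$. By \eqref{sandwich} and Lemma~\ref{FM}(a), for each fixed $t$,
\be\label{upm}
u^-(t-h,\cdot)-o(1)\le u(t,\cdot)\le u^+(t+h,\cdot)+o(1)\quad\hbox{uniformly, as }\tau_0\to-\infty .
\ee
Fix $\Lambda>0$ and a point $(t_0,x_0)$ with $|t_0-T(x_0)|\le\Lambda$. Since $M_\sigma$ only involves a bounded set, \eqref{upm} gives
\[
\E^{-kch}M_\sigma[u^-](t_0-h,x_0)-o(1)\le M_\sigma[u](t_0,x_0)\le\E^{kch}M_\sigma[u^+](t_0+h,x_0)+o(1).
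\]
By Step~1, Proposition~\ref{compare} applies to $u^\pm$ at the points $(t_0\pm h,x_0)$, with constants depending only on $u$, $\varepsilon$ and $\Lambda$. In view of \eqref{liminf}, we let $\tau_0\to-\infty$ along one suitable sequence in \eqref{L2} for $u^+$, and along another one in \eqref{L4} for $u^-$. For $\sigma\ge\sigma_{\varepsilon,\Lambda}$, this yields
\be\label{final}
\begin{aligned}
M_\sigma[u](t_0,x_0)&\le\E^{kch+C\sigma^{-1/5}}w(x_0),\\
w(x_0)&\le\E^{kch+C\sigma^{-1/5}}\big(M_\sigma[u](t_0,x_0)+C_{\varepsilon,\Lambda}\sigma^{-1}W(x_0)\big).
\end{aligned}
\ee

It remains to bound $w$ from below. Take $\varepsilon=\delta$, $t_0=T(x_0)$ and a fixed large $\sigma$. By \eqref{upm}, $u^+(t_0+h,x_0)\ge1/4$ when $\tau_0$ is sufficiently negative. By Lemmas~\ref{heat}(b) and~\ref{Lip}, the middle term of \eqref{L2} for $u^+$ is then at least $W(x_0)/C$. Hence $w\ge W/C$, by \eqref{L2} and \eqref{liminf}.

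Thus $w=\E^{-k\psi}$ is positive and $\psi-cT$ is bounded. This gives (A1). Property (A2) follows from \eqref{final}, by choosing first $\varepsilon$ small and then $\sigma$ large.
\end{proof}

\begin{proposition}\label{order}
If $u$ and $v$ are attached to $w$ and $w'$ respectively, and $w\le w'$, then $u\le v$.
\end{proposition}

\begin{proof}
By (A1), Lemma~\ref{sliding} applies with $t_1=+\infty$. Suppose that case (b) occurs. By (A1), the values of $ct_j+k^{-1}\log w(x_j)$ and of $ct_j+k^{-1}\log w'(x_j)$ are bounded. The common limit of the translates takes values in $(0,1)$, so \eqref{Msigma} gives, for every fixed $\sigma$,
\[
\frac{M_\sigma[u](t_j-h_*,x_j)}{M_\sigma[v](t_j,x_j)}\to\E^{kch_*}\quad\hbox{as }j\to+\infty .
\]
Taking $\sigma$ large and using (A2), we get $w(x_j)>w'(x_j)$ for large $j$. This is a contradiction, so case (a) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-convex}]
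By Propositions~\ref{exist} and~\ref{order}, exactly one entire solution is attached to each positive solution $w$ of \eqref{lin}, and it is the limit of $u^\tau$ as $\tau\to-\infty$. By Proposition~\ref{attached}, every incoming front arises in this way. By (A2), the front determines $w$, and an inequality between two fronts implies the same inequality between the corresponding solutions $w$. Theorem~\ref{th-lin} then gives the bijection. It also shows that $w_\mu\le w_{\mu'}$ if and only if $\mu\le\mu'$, since $w_{\mu'}-w_\mu$ solves \eqref{lin}. The formula for time shifts follows from the definition of $U_\mu$. Finally, (i) and (iii) follow from Lemma~\ref{basic} and from (A1), whose constants depend only on $\varepsilon$, $N$ and $f$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-branch}}

Let $\mu\in\mathcal M(\Sigma)$ and $v=\sum_i\zeta_iU^i_{\mu_i}$. Condition \eqref{emanate} means that $u_\mu-v\to0$ uniformly in $\overline\Omega$ as $t\to-\infty$. By Lemma~\ref{basic}, applied in each $H_i$, the function $v$ satisfies the hypotheses of Lemma~\ref{FM}(b) for sufficiently negative times. This gives a solution $u_\mu$. It is an incoming front, because the nonzero $U^i_{\mu_i}$ are and the convergence is uniform. By Lemma~\ref{basic} it is increasing in time, and by Lemma~\ref{FM}(a) it is the only solution satisfying \eqref{emanate}.

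If $u_\mu=u_{\mu'}$, then $U^i_{\mu_i}-U^i_{\mu_i'}\to0$ uniformly in $\overline{H_i}$ as $t\to-\infty$. These two solutions are equal by Lemma~\ref{FM}(a). Hence $\mu_i=\mu_i'$ for every $i$.

Conversely, let $u$ be an incoming front in $\Omega$. By Lemma~\ref{basic}, the function $\zeta_iu$, viewed as a function in $H_i$, satisfies the hypotheses of Lemma~\ref{FM}(b). Hence there is an entire solution $U^i$ in $H_i$ such that $U^i-\zeta_iu\to0$ uniformly as $t\to-\infty$. It is either zero or an incoming front, so $U^i=U^i_{\mu_i}$ for some measure $\mu_i$, possibly zero, by Theorem~\ref{th-convex}. If all the $\mu_i$ were zero, then $u\to0$ uniformly as $t\to-\infty$, and $u\equiv0$ by Lemma~\ref{FM}(a). Therefore $\mu\in\mathcal M(\Sigma)$ and $u=u_\mu$. \hfill$\Box$

\medskip
Corollary~\ref{cor} follows at once. A measure on a single point is given by its mass, and changing the mass shifts the front in time. If $H_i$ contains an infinite sector, then $\Sigma(H_i)$ contains an arc.

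\subsection{Proof of Theorem~\ref{th-TF}}

{\it Step 1: invasion from a large ball.} As $|y|\to+\infty$ in $\overline{H_i}$, the vector $y/|y|$ approaches $\Sigma(H_i)$. Fix $L'>L+R_1$ so large that, for each $y\in\overline{H_i}$ with $|y|\ge L'$, there is $e\in\Sigma(H_i)$ with $e\cdot y\ge0$. Let $\mathcal Y$ be the set of all these points $y$, for $i=1,\dots,m$. For $y\in\mathcal Y\cap\overline{H_i}$, let $\beta_y$ be equal to $\beta(|\cdot-y|)$ in $\overline{H_i}\setminus B_L$ and to $0$ in the rest of $\overline\Omega$. By the convexity of $H_i$, this is a stationary subsolution. The solution $V_y$ with initial value $\beta_y$ thus increases to a positive stationary solution $p$.

The half-line $\{y+se:s\ge0\}$ stays in $\mathcal Y$. The set of $s\ge0$ such that $p\ge\beta_{y+se}$ is closed. It is also open, by the strong maximum principle and the Hopf lemma. Hence it is $[0,+\infty)$. Along a sequence $s\to+\infty$, the functions $p(\cdot+y+se)$ converge to a stationary solution in a convex domain which lies above $\beta(|\cdot|)$. This limit equals $1$ by \eqref{spread}. Thus $\sup p=1$, and $p\equiv1$ by \eqref{CP}.

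The convergence is uniform in the following sense: for all $\varepsilon,R>0$ there is $\tau$ such that
\be\label{inv}
V_y(t,x)\ge1-\varepsilon\quad\hbox{for }t\ge\tau,\ y\in\mathcal Y,\ d_\Omega(x,y)\le R .
\ee
Otherwise, there are $y_j\in\mathcal Y$ and $x_j$ with $d_\Omega(x_j,y_j)\le R$ and $V_{y_j}(j,x_j)<1-\varepsilon$. Since $V_{y_j}$ is increasing in time, a limit of the functions $V_{y_j}(\cdot,\cdot+y_j)$ stays below $1-\varepsilon$ at some point for all times. But this limit is either a translate of some $V_y$, or the solution with initial value $\beta(|\cdot|)$ in a convex domain. In both cases it tends to $1$.

{\it Step 2: transition fronts are incoming fronts.} There is $R_2$ such that every geodesic ball of $\overline\Omega$ of radius $R_2$ contains the support of some $\beta_y$ with $y\in\mathcal Y$. Let $u$ be a transition front, and let $u(t,x)\ge\varepsilon$. By Definition~\ref{TF}(ii), $x$ lies in $\overline{\Omega_t^+}$ or within distance $M_{\varepsilon/2}$ of $\Gamma_t$. By Definition~\ref{TF}(i) and (ii), there is a geodesic ball of radius $R_2$ in which $u(t,\cdot)\ge\beta(0)$, and whose distance to $x$ is bounded independently of $(t,x)$. Comparison and \eqref{inv} then give \eqref{P} with $t_\varepsilon=+\infty$.

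Suppose that $u(t_j,x_j)\ge\varepsilon$ with $t_j\to-\infty$ and $x_j\to x$. Applying \eqref{P} with every smaller $\varepsilon$, we get $u(\cdot,x)\equiv1$, which is false. Hence $u(t,\cdot)\to0$ locally uniformly as $t\to-\infty$. So $u$ is an incoming front, and Theorem~\ref{th-branch} applies.

{\it Step 3: the convex case.} Let $\Omega$ be convex, and let $p$ be a stationary solution with $\sup p=1$. The Harnack inequality for $1-p$ gives a point $y$ such that $p\ge\beta(|\cdot-y|)$. Then $p\equiv1$ by \eqref{spread}, which proves \eqref{CP}. \hfill$\Box$

\section{Some applications}

We end with three examples. Points are written $x=(x_1,x')$, and $\mathbf e_1=(1,0,\dots,0)$.

\medskip
{\it Example 1: widening branches.} For $q\ge1$, let
\[
H=\big\{x:\ x_1>(1+|x'|^2)^{q/2}-2\big\}.
\]
The width of $H$ grows like $x_1^{1/q}$. For every $q>1$, we have $\Sigma(H)=\{\mathbf e_1\}$. Hence $H$ has exactly one incoming front up to time shifts, even when its width grows almost linearly. By \eqref{position} and \eqref{chi}, this front reaches the point $s\mathbf e_1$ at time $-s/c+O(\log s)$ as $s\to+\infty$.

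Now attach $m$ such branches, with arbitrary exponents $q_i>1$, to a junction satisfying \eqref{CP}. Every transition front is then determined by the set of branches from which it comes and by one time shift for each of them, exactly as for cylindrical branches. The picture changes at $q=1$. There $\Sigma(H)$ is a spherical cap, and every nonzero finite measure on this cap gives a different front.

\medskip
{\it Example 2: funnels.} The domains of \cite{HZ} consist of a half-cylinder joined to a circular cone of half-angle less than $\pi/2$. They have two convex branches, and $\Sigma$ is the disjoint union of a point and a closed spherical cap. The solution studied in \cite{HZ} is an incoming front that tends to $0$ uniformly in the cone as $t\to-\infty$. It thus corresponds to a Dirac mass at the isolated point. Theorem~\ref{th-branch} gives all the other incoming fronts: those that come out of the cone, and those that come from both sides at once. This holds for every radius and every angle, including the values for which blocking occurs.

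\medskip
{\it Example 3: slabs and half-spaces.} Let $H=\R^j\times\mathcal O$, where $1\le j<N$ and $\mathcal O$ is a bounded smooth convex domain containing the origin. Then $\Sigma(H)=\mathbb S^{j-1}\times\{0\}$ and, with $o=0$, $w_e=\E^{ke\cdot x}$. The initial values in Theorem~\ref{th-convex} do not depend on the variable in $\mathcal O$. Hence no transition front in $H$ depends on this variable, however large $\mathcal O$ is.

In the half-space $\{x_1>0\}$, the set $\Sigma(H)$ is a closed hemisphere. For $e=(e_1,e')$, the function $w_e$ is a multiple of $\E^{ke'\cdot x'}\cosh(ke_1x_1)$. By \eqref{position}, a Dirac mass then produces a front that stays within a bounded time of the pattern formed by a planar front and its mirror image. In a general convex domain, $w_e$ accounts in the same way for all the reflections on the boundary.

\begin{thebibliography}{99}
\bibitem{AC} B. Andrews, J. Clutterbuck, Time-interior gradient estimates for quasilinear parabolic equations, Indiana Univ. Math. J. 58 (2009).
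\bibitem{AW} D. G. Aronson, H. F. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, Adv. Math. 30 (1978), 33--76.
\bibitem{BSS} G. Barles, H. M. Soner, P. E. Souganidis, Front propagation and phase field theory, SIAM J. Control Optim. 31 (1993), 439--469.
\bibitem{BBC} H. Berestycki, J. Bouhours, G. Chapuisat, Front blocking and propagation in cylinders with varying cross section, Calc. Var. Partial Differential Equations 55 (2016).
\bibitem{BH} H. Berestycki, F. Hamel, Generalized transition waves and their properties, Comm. Pure Appl. Math. 65 (2012), 592--648.
\bibitem{BHM} H. Berestycki, F. Hamel, H. Matano, Bistable traveling waves around an obstacle, Comm. Pure Appl. Math. 62 (2009), 729--788.
\bibitem{BL} H. Berestycki, P.-L. Lions, Une m\'ethode locale pour l'existence de solutions positives de probl\`emes semi-lin\'eaires elliptiques dans $\R^N$, J. Analyse Math. 38 (1980), 144--187.
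\bibitem{EF} P. Ernst, S. Franceschi, Asymptotic behavior of the occupancy density for obliquely reflected Brownian motion in a half-plane and Martin boundary, arXiv:2004.06968.
\bibitem{FM} P. C. Fife, J. B. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, Arch. Ration. Mech. Anal. 65 (1977), 335--361.
\bibitem{G} H. Guo, Transition fronts in unbounded domains with multiple branches, arXiv:1910.06455.
\bibitem{GH} H. Guo, F. Hamel, Monotonicity of bistable transition fronts in $\R^N$, J. Elliptic Parabol. Equ. 2 (2016), 145--155.
\bibitem{GHS} H. Guo, F. Hamel, W.-J. Sheng, On the mean speed of bistable transition fronts in unbounded domains, J. Math. Pures Appl. 136 (2020), 92--157.
\bibitem{GW} H. Guo, K. Wang, Some new bistable transition fronts with changing shape, arXiv:2404.09237.
\bibitem{GWZ} H. Guo, K. Wang, M. Zhou, The Hamel--Nadirashvili conjecture for the Fisher--KPP equation, arXiv:2610.27896.
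\bibitem{H} F. Hamel, Bistable transition fronts in $\R^N$, Adv. Math. 289 (2016), 279--344.
\bibitem{HN} F. Hamel, N. Nadirashvili, Travelling fronts and entire solutions of the Fisher--KPP equation in $\R^N$, Arch. Ration. Mech. Anal. 157 (2001), 91--163.
\bibitem{HZ} F. Hamel, M. Zhang, Reaction-diffusion fronts in funnel-shaped domains, arXiv:2102.08017.
\bibitem{I} T. Ilmanen, Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature, J. Differential Geom. 38 (1993), 417--461.
\bibitem{LY} P. Li, S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986), 153--201.
\bibitem{MRR} R. Monneau, J.-M. Roquejoffre, V. Roussier-Michon, Travelling graphs for the forced mean curvature motion in an arbitrary space dimension, arXiv:1107.0896.
\bibitem{P} A. Pauthier, Entire solution in cylinder-like domains for a bistable reaction-diffusion equation, arXiv:1604.00928.
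\bibitem{Pe} M. Petit, Martin boundary of a degenerate reflected Brownian motion in a wedge, arXiv:2411.02156.
\bibitem{W} F.-Y. Wang, Analysis for Diffusion Processes on Riemannian Manifolds, World Scientific, 2014.
\bibitem{KW} K. Wang, Lipschitz property of bistable or combustion fronts and its applications, arXiv:2010.11615.
\bibitem{YSW} Y.-Y. Yan, W.-J. Sheng, Z.-C. Wang, Transition fronts of combustion reaction-diffusion equations in domains with multiple cylindrical branches, arXiv:2603.22907.
\bibitem{Z} A. Zlato\v{s}, Propagation of reactions in inhomogeneous media, Comm. Pure Appl. Math. 70 (2017), 884--949.
\end{thebibliography}

\end{document}
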